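\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Total loss of regularity for 3D Euler]{Total loss of regularity for the 3D incompressible Euler equation in borderline spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Bourgain and Li proved that a small $H^{5/2}$ perturbation of smooth data can make the $H^{5/2}$ norm of a 3D Euler flow unbounded near $t=0$. We show that such a perturbation can destroy all Sobolev regularity at once. The perturbed solution is classical, conserves energy, and is unique among weak solutions obeying the energy inequality, yet at every positive time it lies in $H^s$ for no $s>0$. The same holds for perturbations in $W^{3/p+1,p}$, $1<p<\infty$, and in $B^{3/p+1}_{p,q}$, $1\le p\le\infty$, $q>1$. The conditions $s>0$ and $q>1$ are both necessary. The loss also occurs for compactly supported data, and in a time-integrated form it is generic. The mechanism is that \emph{a pulse of Lagrangian deformation triggers a centrifugal instability}.
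\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem for an ideal incompressible fluid in three dimensions,
\begin{align}\label{euler}
\begin{cases}
\partial_tu+(u\cdot\nabla)u+\nabla p=0,\quad (t,x)\in[0,T]\times\R^3,\\
\nabla\cdot u=0,\\
u|_{t=0}=u_0.
\end{cases}
\end{align}
By a \emph{smooth solution} we mean one that lies in $C([0,T];H^m)$ for every $m$. An \emph{admissible solution} is a distributional solution which is weakly continuous in time with values in $L^2$ and satisfies $\|u(t)\|_2\le\|u_0\|_2$ for all $t$.

The problem \eqref{euler} is locally wellposed in $W^{s,p}$ for $s>3/p+1$, $1<p<\infty$, by Kato and Ponce \cite{KP}, and in $B^{3/p+1}_{p,1}$ by Chae \cite{Chae} and Pak and Park \cite{PP}. Bourgain and Li \cite{BL,BL3} proved that it is illposed in the borderline spaces $W^{3/p+1,p}$ and $B^{3/p+1}_{p,q}$, $1<p<\infty$, $q>1$, and likewise in 2D. In the model case they perturb a given smooth datum slightly in $H^{5/2}$ so that
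\begin{align}\label{BLloss}
\operatorname*{ess\,sup}_{0<t\le t_0}\|u(t)\|_{H^{5/2}}=\infty\qquad\text{for all }t_0>0.
\end{align}
Shorter proofs of critical illposedness were found by Elgindi and Jeong \cite{EJ} and by Kim and Jeong \cite{KJ}. Other critical classes have since been treated: see Cozzi, Harrison and Radke \cite{CHR} and Shikh Khalil \cite{SK} in 2D, and Bang and Cheskidov \cite{BC} for axisymmetric flows. In these works the norm that becomes infinite is itself critical.

A loss of a positive number of derivatives is known for \emph{supercritical} data. C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} obtained an instantaneous gap loss in 2D. In 3D, Luo \cite{Luo} proved norm inflation from $H^s$ to $H^s$ for $0<s<5/2$. Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} constructed vorticities in $H^s$, $0<s<3/2$, whose exponent at time $t$ drops to $(s-ct)/(1+ct)$. In another direction, finite time blowup of $\|\nabla u\|_\infty$ from smooth data was recently obtained by OpenAI (see the exposition of Zheng \cite{Zheng}) and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. None of these theorems answers the following

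\begin{ques}\label{ques}
How much regularity can a solution with data in $H^{5/2}(\R^3)$ lose instantaneously? Does it keep any regularity beyond finite energy?
\end{ques}

As far as we know, even an instantaneous exit from $H^{5/2-\delta}$, for some $\delta>0$, had not been established. Our answer is that everything can be lost.
\medskip

\noindent\textbf{Theorem.} Near every smooth datum, in any of the borderline spaces above, there is a datum whose unique admissible solution satisfies $u(t)\notin H^s$ for every $s>0$ and every $0<t\le T$.
\medskip

For the precise statements we use one strong norm on the data and one weak seminorm on the solution. For $q>1$, $0<s<1$ and a ball $O$, put
\begin{align*}
\|f\|_{\mathcal X_q}=\|f\|_{B^4_{1,q}}+\|\curl f\|_\infty,\qquad
[f]_{s,O}=\iint_{O\times O}\frac{|f(x)-f(x')|}{|x-x'|^{3+s}}\,dx\,dx'.
\end{align*}
The space $\mathcal X_q$ embeds in $L^2$, in $B^{3/p+1}_{p,q}$ for $1\le p\le\infty$, and in $W^{3/p+1,p}$ for $1<p<\infty$, $q\le\min(p,2)$. Uniformly over balls of radius at most one,
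\begin{align}\label{weaknorm}
[f]_{s,O}\lesssim\|f\|_{B^{s'}_{p,\infty}},\qquad s<s',\quad 1\le p\le\infty .
\end{align}

\begin{thm}[Non-compact case]\label{thm1}
Let $u^{(g)}$ be any smooth solution on $[0,T]$, and let $q>1$, $\epsilon>0$. There is a divergence-free $u_0^{(p)}\in C^\infty(\R^3)$ with the following properties.
\begin{enumerate}
\item $\|u_0^{(p)}\|_{\mathcal X_q}<\epsilon$, and $u_0^{(p)}\in\mathcal X_{q'}$ for every $q'>1$.
\item The datum $u_0=u^{(g)}(0)+u_0^{(p)}$ has exactly one admissible solution $u$ on $[0,T]$. It belongs to $C([0,T];L^2)$ and conserves energy.
\item The solution is classical: $u\in C^1([0,T];C^m_{loc}(\R^3))$ for every $m$.
\item For every $0<t\le T$ and every $0<s<1$,
\begin{align*}
\sup_{x\in\R^3}\,[u(t)]_{s,B(x,1)}=\infty .
\end{align*}
Hence $u(t)\notin B^s_{p,\infty}$ for all $s>0$ and $1\le p\le\infty$. In particular $u(t)\notin H^s$.
\end{enumerate}
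\end{thm}

\begin{rem}
The theorem is optimal at both ends. It fails for $q=1$ by \cite{Chae,PP}, and the $L^2$ norm cannot grow. It also has no planar analogue, since every datum in $H^2(\R^2)$ has an admissible solution bounded in $H^1$.
\end{rem}

The loss is not an effect of spatial infinity. Call a vector field \emph{symmetric} if $u(Qx)=Qu(x)$ for every $Q\in SO(3)$ that maps the vertical axis onto itself. This means that $u$ is axisymmetric, with $u^r$ even and $u^\theta,u^z$ odd in $z=x_3$.

\begin{thm}[Compact case]\label{thm2}
Let $u^{(g)}$ be a symmetric smooth solution on $[0,T]$ with $u^{(g)}(0)\in C_c^\infty(B(0,1))$, for instance $u^{(g)}=0$. Given $q>1$ and $\epsilon>0$, there is a divergence-free $u_0^{(p)}$ with the following properties.
\begin{enumerate}
\item $u_0^{(p)}$ is supported in $\overline{B(0,1)}$ and has continuous vorticity.
\item Statements (1) and (2) of Theorem \ref{thm1} hold.
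\item $[u(t)]_{s,B(0,\varrho)}=\infty$ for all $0<t\le T$, $0<s<1$ and $\varrho>0$.
\end{enumerate}
\end{thm}

We do not know whether the symmetry can be removed from Theorem \ref{thm2}, and we do not treat the torus. The last result needs no symmetry.

\begin{thm}[Generic case]\label{thm3}
Let $\mathcal Y$ be the closure of the divergence-free $C_c^\infty$ fields in $L^2\cap W^{3/p+1,p}$, $1<p<\infty$, or in $L^2\cap B^{3/p+1}_{p,q}$, $1\le p\le\infty$, $q>1$. For example, $\mathcal Y$ may be the space of all divergence-free $H^{5/2}$ fields. For $u_0$ in a dense $G_\delta$ subset of $\mathcal Y$, every admissible solution, on any interval $[0,T]$, satisfies
\begin{align*}
\int_0^T\|u(t)\|_{H^s}\,dt=\infty\qquad\text{for every }s>0.
\end{align*}
\end{thm}

We now outline the proofs. Small $H^{5/2}$ data spread over $J$ dyadic scales have velocity gradient $o(\sqrt J)$. This is enough for \eqref{BLloss}, but to inflate every $H^s$ norm we need an amplification that beats every power of $2^J$. We obtain it in three steps.

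\begin{itemize}
\item[Step 1.] A pulse of Lagrangian deformation. We nest $n$ weak pairs of vortex rings over $O(n^2)$ scales. They stretch a neighborhood of the origin along the axis by a factor of at least $n^{20}$, and then compress it again. Nested rings were used in \cite{BL,BL3,KJ}. The idea of shaping them so that they stay effective over a long range of deformations appears in \cite{BC}. We add rings of the opposite sign to end the pulse, which is what gives a conclusion at every time.

\item[Step 2.] An unstable column. The pulse turns a tiny swirl into a thin column which makes about $n^3$ turns. The column is centrifugally unstable in the sense of Rayleigh (cf.\ \cite{Bayly}), but it persists because it varies slowly along the axis. Its profile is chosen so that short waves grow, to leading order, at the maximal rate allowed by the $L^2$ energy estimate. They are amplified by $e^{n^3}$, while all other quantities in the problem are $e^{o(n^3)}$.

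\item[Step 3.] A wave of large amplitude. We follow a wave of frequency $\lambda=e^{n^3/10}$ from amplitude below $\lambda^{-10}$ up to amplitude $\lambda^{-s/3}$. The amplitude equation is that of \cite{CC,LH,FV}. Lifting the equation to an angle variable in Lagrangian coordinates and truncating the background in frequency are devices also used in \cite{Zheng,ABC}. Our wave, however, has gradient nearly $\lambda$, and its mean flow shifts its phase by many periods, as in Cheverry's cascade of phases \cite{Ch}. We therefore make no asymptotic expansion. We take the flow of the phase-averaged velocity as an unknown and solve the exact system by a Cauchy--Kovalevskaya argument which is uniform in $\lambda$.
\end{itemize}

Section \ref{s2} collects standard facts. The column is studied in Section \ref{s3}, the rings in Section \ref{s4}, and the wave in Section \ref{s5}. In Section \ref{s6} we glue infinitely many patches, in the spirit of \cite{BL}, and prove the theorems.

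\section{Notation and preliminaries}\label{s2}
We write $X\lesssim Y$ if $X\le CY$, where $C$ does not depend on the large parameter $n$ introduced later. We put $\tau=n^3$ and write
\begin{align*}
X\lessapprox Y\quad\text{if, for every }\delta>0,\quad X\le C_\delta e^{\delta\tau}Y .
\end{align*}
A quantity is \emph{negligible} if it is $O(e^{-K\tau})$ for every $K$. Constants are uniform in time and may depend on the number of derivatives taken. Matrices carry the operator norm, $(\nabla v)_{ij}=\partial_jv_i$, and $\Sym$ denotes the symmetric part. The projector $P_{\le\mu}$ has a smooth radial symbol, equal to one on $B(0,\mu)$ and supported in $B(0,2\mu)$.

The following facts are classical. For (1) see \cite[Section 4.4]{Lions} and \cite{BDS}. Part (2) is the $H^m$ energy estimate for a difference, and (3) is the logarithmic potential estimate. For these, and for the Beale--Kato--Majda criterion, see \cite{MB}.

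\begin{lem}\label{std}
\begin{enumerate}
\item If $u$ is admissible and $v$ is a smooth solution, then
\begin{align}\label{ws}
\|u(t)-v(t)\|_2\le\|u(0)-v(0)\|_2\exp\int_0^t\|\nabla v\|_\infty .
\end{align}
\item Let $v$ be a smooth solution on $[0,1]$ of \eqref{euler} with an added force $f$. Let $m\ge3$, let $u_0\in H^\infty$ be divergence-free, and put
\begin{align*}
\delta=\bigl(\|u_0-v(0)\|_{H^m}+\|f\|_{L^1_tH^m}\bigr)\exp\bigl(C_m+C_m\|v\|_{L_t^\infty H^{m+1}}\bigr).
\end{align*}
If $\delta\le1$, then $u_0$ has a smooth solution $u$ on $[0,1]$, and $\|u-v\|_{L^\infty_tH^m}\le\delta$.
\item If $\omega$ is supported in a ball of radius $R$, $\|\omega\|_\infty\le a$, and $R\|\nabla\omega\|_\infty\le ae^K$ with $K\ge1$, then $\|\nabla\curl(-\Delta)^{-1}\omega\|_\infty\lesssim aK$.
\end{enumerate}
\end{lem}

Let $x_h=(x_1,x_2,0)$, $r=|x_h|$ and $x^\perp=e_3\times x$. A symmetric divergence-free field has the form $v=b+\Omega x^\perp$, where $b=v^re_r+v^ze_3$ and $\curl b=\xi x^\perp$. The functions $\xi$ and $\Gamma=r^2\Omega$ are odd in $z$, and \eqref{euler} reads
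\begin{align}\label{axi}
\partial_t\Gamma+b\cdot\nabla\Gamma=0,\qquad
\partial_t\xi+b\cdot\nabla\xi=r^{-4}\partial_z(\Gamma^2),\qquad
b=\curl(-\Delta)^{-1}(\xi x^\perp).
\end{align}
We have $b^r=0$ on the axis and $b^z=0$ on $\{z=0\}$. The Biot--Savart law gives
\begin{align}\label{strain}
\nabla b(0)=S\operatorname{diag}(-\tfrac12,-\tfrac12,1),\qquad S=\int\xi\,\mathcal K\,dx,\qquad\mathcal K(x)=\frac3{4\pi}\frac{r^2z}{|x|^5}.
\end{align}
Such a strain generates the volume-preserving maps $\Lambda_Dx=e^{-D/2}x_h+e^Dze_3$.

\section{A swirling column under axial stretching}\label{s3}
Fix $\phi_1\in C_c^\infty(0,\infty)$ and an odd $\phi_2\in C_c^\infty(\R)$, both of Gevrey order $4/3$, with
\begin{align}\label{profile}
\phi_1(1)=\tfrac12,\qquad\phi_1'(1)=-2,\qquad|r\phi_1'(r)|\le2,\qquad|\phi_2|\le1=\phi_2(1).
\end{align}
To get $\phi_1$, mollify a piecewise linear function of $\log r$. Put $f_0(y)=|y_h|^2\phi_1(|y_h|)\phi_2(y_3)$. Let $\chi\in C_c^\infty$ be axisymmetric, of the same Gevrey order, supported away from the axis, and equal to one on a neighborhood $\mathcal O$ of $\supp f_0$.

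Suppose that in the two transport equations of \eqref{axi} we add to $b$ an external drift $\dot D(t)(ze_3-\frac12x_h)+b^{ex}$, with $D(0)=0$. As in Lundgren's treatment of strained vortices \cite{Lund}, we pass to the stretched frame. For parameters $\ell,\nu>0$ set
\begin{align}\label{frame}
N=e^D,\quad x=\ell\Lambda_Dy,\quad\Gamma=\nu\ell^2f(t,y),\quad\xi=\nu\ell^{-1}Ng(t,y),\quad h=\ell^{-1}\chi\Lambda_D^{-1}b^{ex}.
\end{align}
As long as $f$ and $g$ are supported in $\mathcal O$, the equations become
\begin{align}\label{col}
\begin{cases}
\partial_tf+(w+h)\cdot\nabla f=0,\\
\partial_tg+\dot Dg+(w+h)\cdot\nabla g=\nu\chi|y_h|^{-4}\partial_3(f^2),\\
w=\nu N^{-1}\curl\,(-\partial_1^2-\partial_2^2-N^{-3}\partial_3^2)^{-1}(\chi gy^\perp).
\end{cases}
\end{align}
We use the Gevrey energy method (cf.\ \cite{LO}), with the norms
\begin{align*}
\|F\|_{(j)}=\|m_j\hat F\|_2,\qquad m_j(\zeta)=\langle\zeta\rangle^j\exp\bigl((2-t)\langle\zeta\rangle^{2/3}\bigr).
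\end{align*}
The point of the next lemma is that it requires no upper bound on $N$.

\begin{lem}[Persistence of the column]\label{lemcol}
Let $D\in C^1[0,1]$ satisfy $D(0)=0$ and $\dot D\ge-C_1$. Let $h$ be axisymmetric with $\sup_t\|h\|_{(5)}\le\delta_h$. If $\nu+\delta_h$ is small in terms of $C_1$, then \eqref{col} has a unique smooth solution on $[0,1]$ with data $(f_0,0)$. The functions $f,g$ are supported in a fixed compact subset of $\mathcal O$, and
\begin{align}\label{colest}
\|g\|_{H^m}\lesssim\nu,\qquad\|w\|_{H^m}\lesssim\nu^2,\qquad\|f-f_0\|_{H^m}\lesssim\nu^2+\delta_h,
\end{align}
with constants depending only on $m$ and $C_1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemcol}]
\texttt{Step 1}. The velocity. Since $N\ge e^{-C_1}$,
\begin{align*}
N(|\zeta_h|^2+N^{-3}\zeta_3^2)\gtrsim N|\zeta_h|^2+N^{-2}|\zeta|^2\ge|\zeta_h|^{4/3}|\zeta|^{2/3}.
\end{align*}
Thus $|\hat w|\lesssim\nu|\zeta|^{1/3}|\zeta_h|^{-4/3}|\hat F|$, where $F=\chi gy^\perp$. This field is odd in $y_h$ and has fixed compact support, so $|\hat F(\zeta_h,\zeta_3)|\lesssim|\zeta_h|\,\|\hat F(\cdot,\zeta_3)\|_{L^2(\R^2)}$. We use this bound for $|\zeta_h|\le1$, where $|\zeta_h|^{-1/3}$ is square integrable and $m_j(\zeta)\lesssim m_j(0,\zeta_3)$. The result is
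\begin{align}\label{west}
\|w\|_{(j)}\lesssim\nu\|g\|_{(j+1/3)},\qquad\|w\|_{H^m}\lesssim\nu\|g\|_{H^{m+1}}.
\end{align}

\texttt{Step 2}. The energy estimate. For $3\le j\le5$,
\begin{align*}
|m_j(\zeta)-m_j(\zeta')|\,|\zeta'|\lesssim\langle\zeta\rangle^{1/3}\bigl(m_1(\zeta-\zeta')m_{j+1/3}(\zeta')+m_{j-1/3}(\zeta-\zeta')m_1(\zeta')\bigr).
\end{align*}
This follows from the subadditivity of $\langle\cdot\rangle^{2/3}$, together with the mean value theorem if $|\zeta-\zeta'|\le|\zeta'|/2$, and with $|\zeta|,|\zeta'|\le3|\zeta-\zeta'|$ otherwise. After commuting the weight with a drift $c$ and integrating by parts, Young's inequality gives
\begin{align*}
|\langle c\cdot\nabla F,F\rangle_{(j)}|\lesssim\|c\|_{(3)}\|F\|_{(j+1/3)}^2+\|c\|_{(j-1/3)}\|F\|_{(3)}\|F\|_{(j+1/3)}.
\end{align*}
For the source term, the usual product estimate gives
\begin{align*}
|\langle\chi|y_h|^{-4}\partial_3(f^2),g\rangle_{(14/3)}|\lesssim\|f^2\|_{(16/3)}\|g\|_{(5)}\lesssim\|f\|_{(3)}\|f\|_{(16/3)}\|g\|_{(5)}.
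\end{align*}
Let $\mathcal E=\|f\|_{(5)}^2+\|g\|_{(14/3)}^2$ and $\mathcal D=\|f\|_{(16/3)}^2+\|g\|_{(5)}^2$. The time derivative of the weight produces $\mathcal D$, and by \eqref{west} we obtain
\begin{align*}
\tfrac12\dot{\mathcal E}+\mathcal D\le C_1\mathcal E+C(\nu\mathcal E^{1/2}+\delta_h)\mathcal D.
\end{align*}
Hence $\mathcal E\lesssim1$ on $[0,1]$ when $\nu+\delta_h$ is small.

\texttt{Step 3}. Conclusion. The same estimate holds for Galerkin approximations with radial frequency cutoffs, which preserve axisymmetry. This gives existence. For bounded $N$ we have $\|w\|_{H^1}\le C(N)\|g\|_2$, so an $H^1\times L^2$ estimate for the difference of two smooth solutions gives uniqueness. The drift is now bounded in every $H^m$ and the source is $O(\nu)$, so $\|g\|_{H^m}\lesssim\nu$. The other bounds in \eqref{colest} follow from \eqref{west} and the equation for $f$. Finally, the supports move with speed $O(\nu^2+\delta_h)$.
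\end{proof}

\section{Local construction of an unstable flow}\label{s4}
In this section and the next we fix $1<q<\infty$ and $\epsilon,s\in(0,1)$. We also fix a symmetric smooth solution $v^{(g)}$ on $[0,1]$ such that $v^{(g)}(0)\in C_c^\infty(B(0,1))$ and $\curl v^{(g)}(0)=0$ near the origin. Put $C_g=1+\sup_t\|\nabla v^{(g)}\|_\infty$.

We first describe the rings. Let $\eta\in C_c^\infty$ be axisymmetric, odd in $z$, nonnegative for $z>0$, not identically zero, and supported away from $\{rz=0\}$. Then $\sigma(D)=\int\eta(x)\mathcal K(\Lambda_Dx)\,dx$ is positive and $O(e^{-2|D|})$. We normalize $\eta$ so that $\int\sigma=1$, and define
\begin{align*}
\eta_L=\int_{-2L}^{2L}\eta\circ\Lambda_c\,dc,\qquad\sigma_L(D)=\int\eta_L(x)\mathcal K(\Lambda_Dx)\,dx=\int_{-2L}^{2L}\sigma(D-c)\,dc.
\end{align*}
There is $L_0$ such that for $L\ge L_0$
\begin{align}\label{sig}
0<\sigma_L\le1,\qquad\sigma_L\ge\tfrac12\ \text{ on }[-L,L],\qquad\sigma_L(D)\le C_Le^{-D}.
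\end{align}
Set $\beta=\frac13(1-\frac1q)$ and $L=\max(L_0,4C_g,700/\beta)$. Let $M$ be large in terms of $L,\epsilon,s$, and put $M'=e^{3M}$, $L'=L+2(M+M')$. Finally let $n$ be large, and put
\begin{align*}
\Sigma=n^\beta,\qquad\alpha=\Sigma/n,\qquad\ell_k=e^{-kn},\qquad\ell=\ell_{n+1},\qquad0<\nu\le n^{-17}.
\end{align*}
Note that $\alpha\Sigma\to0$. Call an index $1\le k\le n$ \emph{negative} if $M'<\alpha k\le M'+M$, and \emph{positive} otherwise. Set $(\eta^k,\sigma^k)=(\eta_L,\sigma_L)$ for positive $k$, and $(\eta^k,\sigma^k)=(-\eta_{L'},-\sigma_{L'})$ for negative $k$. Let $v_*$ be the symmetric field with
\begin{align*}
\xi=\sum_{k=1}^n\alpha\ell_k^{-1}\eta^k(x/\ell_k),\qquad\Gamma=\nu\ell^2f_0(x/\ell).
\end{align*}

The moments of $\eta^kx^\perp$ of order zero and one vanish. Its velocity $V^k$ therefore decays like $|x|^{-4}$ and lies in every $W^{m,1}$. The dyadic block of $\ell_kV^k(\cdot/\ell_k)$ at frequency $2^j$ has $L^1$ norm $\lesssim2^{-4j}\min\{(2^j\ell_k)^4,(2^j\ell_k)^{-1}\}$. The swirl is estimated in the same way, and so
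\begin{align}\label{small}
\|v_*\|_{\mathcal X_q}\lesssim\alpha n^{1/q}+\nu\to0.
\end{align}

Write $v^{(g)}(0)=\curl\Psi^{(g)}$ with $\Psi^{(g)}\in C_c^\infty(B(0,R_0))$, $\frac12<R_0<1$. By averaging over rotations we may take $\Psi^{(g)}$ symmetric. Let $\chi_0\in C_c^\infty(B(0,\frac12))$ be radial and equal to one on $B(0,\frac14)$. We define $v$ as the solution with datum
\begin{align}\label{data}
v(0)=\curl\Psi,\qquad\Psi=\Psi^{(g)}+\chi_0(-\Delta)^{-1}\curl v_*.
\end{align}
The difference $v(0)-v^{(g)}(0)-v_*$ vanishes on $B(0,\frac14)$ and is $O(e^{-n})$ in every $W^{m,1}$.

The pair $(\xi,\Gamma)$ of $v$ splits into pieces $(\xi_k,\Gamma_k)$, $0\le k\le n+1$, with disjoint supports that are carried by the flow. The piece $k=0$ is the outer one, at distance $\sim1$ from the origin; we call its velocity $v^{out}$. The pieces $1\le k\le n$ are the rings and have $\Gamma_k=0$. The piece $k=n+1$ is the column. Let $b_k$ and $S_k$ be associated with $\xi_k$ as in \eqref{axi} and \eqref{strain}, and put
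\begin{align*}
D_k(t)=\int_0^t\sum_{0\le j<k}S_j,\qquad D=D_{n+1},\qquad N=e^D.
\end{align*}

\begin{lem}[Control of the pieces]\label{lemring}
For large $n$ and all $0<\nu\le n^{-17}$, the solution $v$ is smooth on $[0,1]$ and has the following properties.
\begin{enumerate}
\item $|S_0|\le C_g$, and $\frac12\le S_k/(\alpha\sigma^k(D_k))\le2$ for $1\le k\le n$.
\item $\|v^{out}\|_{H^m}\lesssim1$ for every $m$, and $\|\nabla b_k\|_\infty\lesssim\alpha\Sigma$ for $1\le k\le n$.
\item In the variables \eqref{frame}, the column is given by Lemma \ref{lemcol}, with $C_1=C_g+3M$ and $\delta_h=e^{-n/2}$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemring}]
Choose $c>0$, independent of $n$, so that the trajectories of $v^{(g)}$ starting in the outer piece avoid $B(0,2c)$. Suppose that on some interval $[0,T]$ the solution is smooth, (1) holds, and in addition:
\begin{itemize}
\item[(a)] for $1\le k\le n$ we have $|\nabla b|\le10\Sigma$ on $\supp\xi_k$, and trajectories in this set satisfy
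\begin{align}\label{traj}
\Bigl|\log\frac{r(t)}{r(0)}+\frac{D_k(t)}2\Bigr|+\Bigl|\log\frac{z(t)}{z(0)}-D_k(t)\Bigr|\le1;
\end{align}
\item[(b)] the column is supported in $\ell\Lambda_D\mathcal O$;
\item[(c)] $\|v^{out}-v^{(g)}\|_{H^3}\le1$, and the outer piece avoids $B(0,c)$.
\end{itemize}
We shall prove (2) and (3) and improve every assumption strictly. The same computation shows that the assumptions hold at $t=0$. Since the vorticity stays bounded, continuity and the Beale--Kato--Majda criterion then finish the proof.

By (1) and \eqref{sig},
\begin{align}\label{Dbd}
-C_g-3M\le\dot D_k\le3\Sigma.
\end{align}
So on the $k$th ring both $r$ and $|z|$ lie between $\ell_ke^{-C\Sigma}$ and $\ell_ke^{C\Sigma}$, and $r(t)\lesssim r(0)$. As $\xi_k$ is transported, $\|\xi_kx^\perp\|_\infty\lesssim\alpha$ and $\|\nabla(\xi_kx^\perp)\|_\infty\le\alpha\ell_k^{-1}e^{C\Sigma}$. Lemma \ref{std}(3) gives $\|\nabla b_k\|_\infty\lesssim\alpha\Sigma$.

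For $0\le j\le n$, the field $b_j$ is bounded by $\ell_je^{C\Sigma}$ and is harmonic in $B(0,\ell_je^{-C\Sigma})$. It extends holomorphically, and
\begin{align}\label{taylor}
|b_j(x)-\nabla b_j(0)x|\le e^{C\Sigma}\ell_j^{-1}|x|^2,\qquad x\in\mathbb C^3,\quad|x|\le\ell_je^{-n/2}.
\end{align}
The drift $b^{ex}$ acting on the column is the sum of these remainders. So $h$ is $\chi$ times a function which is holomorphic and $O(e^{-2n/3})$ on a fixed complex neighborhood of $\supp\chi$. Hence $\|h\|_{(5)}\le e^{-n/2}$. Lemma \ref{lemcol} now gives (3) and improves (b).

For $1\le j\le n+1$, the vorticity $\xi_jx^\perp$ is at most $e^{C\Sigma}$ and is supported in $B(0,\ell_je^{C\Sigma})$. Thus the inner pieces induce a velocity which is $O(e^{-n/2})$ in $C^m(\{|x|\ge c/2\})$. The $H^m$ energy estimate for $\curl(v^{out}-v^{(g)})$, which has bounded support, shows that $v^{out}\to v^{(g)}$ in every $H^m$ as $n\to\infty$. This improves (c) and the bound on $S_0$, and completes (2).

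On the $k$th ring we use \eqref{taylor} for $j<k$ and the decay of the Biot--Savart kernel for $j>k$. This gives
\begin{align*}
b=\dot D_k(ze_3-\tfrac12x_h)+b_k+b_k',\qquad\ell_k^{-1}|b_k'|+|\nabla b_k'|\le e^{-n/2}.
\end{align*}
By symmetry $|b_k^r/r|+|b_k^z/z|\lesssim\|\nabla b_k\|_\infty$. Hence $|\nabla b|\le4\Sigma$ there, and the left side of \eqref{traj} is $O(\alpha\Sigma)=o(1)$. This improves (a). If $\Phi$ is the flow of $v$, it also shows that $\mathcal K(\Phi(t,x))=(1+o(1))\mathcal K(\Lambda_{D_k}x)$ on $\supp\xi_k(0)$. The integrand in
\begin{align*}
S_k=\int\xi_k(0,x)\mathcal K(\Phi(t,x))\,dx
\end{align*}
has one sign, so $S_k=(1+o(1))\alpha\sigma^k(D_k)$. This improves (1).
\end{proof}

\begin{lem}[The pulse]\label{lempulse}
If $M$ and then $n$ are large, then
\begin{align*}
\int_0^1N\,dt\ge n^{20},\qquad\int_\epsilon^1N\,dt\le\frac s{30}\int_0^1N\,dt.
\end{align*}
\end{lem}

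\begin{proof}[Proof of Lemma \ref{lempulse}]
Let $D_k^+$ be the contribution of the positive rings to $D_k$. By Lemma \ref{lemring}(1),
\begin{align}\label{Dplus}
0\le D_k^+\le2\alpha kt,\qquad-C_g-3Mt\,\mathbf 1_{\alpha k>M'}\le D_k-D_k^+\le C_g.
\end{align}
Suppose that $j$ is positive and $\alpha jt\le L/4$. If $\alpha j>M'$, then $3Mt\le L/4$. So in all cases $|D_j(t)|\le L$, and therefore $S_j(t)\ge\alpha/4$. At least half of any initial segment of indices is positive, and all positive rings have $S_j\ge0$. It follows that
\begin{align*}
\dot D_k^+(t)\ge\frac18\min\Bigl(\alpha k,\frac L{4t}\Bigr)-\alpha,\qquad\text{hence}\qquad D_k^+(t)\ge\frac L{32}\log\frac{4\alpha kt}L-1.
\end{align*}
For $k=n+1$ this gives $\int_0^1N\gtrsim\Sigma^{L/32}\ge n^{21}$, which proves the first claim.

Since $L\ge64$, the same bound gives $e^{-D_k^+}\le C_L(1+\alpha kt)^{-2}$. Here and below $C_L$ does not depend on $M$. By \eqref{sig}, \eqref{Dplus} and the choice $M'=e^{3M}$,
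\begin{align*}
\sum_{k\text{ positive}}S_k\le C_L\sum_{k\ge1}\frac\alpha{(1+\alpha kt)^2}+C_Le^{3M}\sum_{\alpha k>M'}\frac\alpha{(\alpha kt)^2}\le\frac{C_L}{t^2}.
\end{align*}
A negative ring has $|D_k|\le C_g+2\alpha k\le L'$, so $S_k\le-\alpha/4$. Together the negative rings contribute at most $-M/5$. For large $M$ we conclude that $\dot D\le-M/10$ on $[\epsilon/2,1]$. Then $\int_\epsilon^1N\le10N(\epsilon)/M$ and $\int_{\epsilon/2}^\epsilon N\ge\epsilon N(\epsilon)/2$, and the second claim follows.
\end{proof}

By Lemma \ref{std}(2), the quantity $\nu\int_0^1N$ depends continuously on $\nu$. It tends to zero with $\nu$ by \eqref{Dbd}, and it is at least $n^3$ at $\nu=n^{-17}$. We fix $\nu$ so that it equals $\tau=n^3$, and set
\begin{align}\label{G}
G(t)=\exp\Bigl(\nu\int_0^tN\Bigr),\qquad\text{so that}\quad G(1)=e^\tau,\quad G(\epsilon)\ge e^{(1-s/30)\tau}.
\end{align}
Along the flow $\Phi$ of $v$, a short wave with initial wave vector $e_3$ has an amplitude $a$ which obeys
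\begin{align}\label{amp}
\partial_ta=-\mathbf Aa+2\frac{\mathbf k\cdot\mathbf Aa}{|\mathbf k|^2}\mathbf k,\qquad\mathbf A=(\nabla v)\circ\Phi,\quad\mathbf k=(\nabla\Phi)^{-T}e_3.
\end{align}
This equation conserves $a\cdot\mathbf k$. The next proposition says that $G$ bounds the growth of all perturbations, and that one wave attains the bound.

\begin{prop}\label{propback}
The solution $v$ has the following properties on $[0,1]$.
\begin{enumerate}
\item $\|\Psi\|_{H^m}+\|v(t)\|_{H^m}+\|\Phi(t)-\id\|_{H^m}\lessapprox1$ for every $m$.
\item $\exp\int_{t'}^t\|\Sym\nabla v\|_\infty\lessapprox G(t)/G(t')$ for $t'\le t$.
\item Let $x_0=(\ell,0,\ell)$. Then $\sup_t|\Phi(t,x_0)|\to0$. There is a symmetric field $a_0\in C_c^\infty(B(0,R_0))$, with $a_0\cdot e_3=0$ and $\|a_0\|_{H^m}\lessapprox1$ for every $m$, such that the solution of \eqref{amp} with $a(0)=a_0$ satisfies $|a(t,x_0)|\gtrapprox G(t)$.
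\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{propback}]
By \eqref{Dbd}, $\nu N\lesssim\Sigma\tau\le n^4$. Since $\nu\le n^{-17}$, we get
\begin{align}\label{nuN}
\nu N^{1/2}=o(1),\qquad N^{3/2}(\nu^2+e^{-n/2})=o(1).
\end{align}
We have $\xi_{n+1}x^\perp=\nu N^{1/2}gy^\perp$, so $\|\nabla b_{n+1}\|_\infty\lesssim\Sigma$ by Lemma \ref{std}(3). Summing over all pieces gives $\|\nabla b\|_\infty\lesssim\Sigma^2\le n$.

(1) By \eqref{data}, \eqref{colest} and Lemma \ref{lemring}(2), the $H^m$ norms of $\Psi$ and $\Omega$ are $e^{O(n^2)}$. The field $b$ solves the Euler equation with force $\Omega^2x_h$. The energy estimate therefore gives the same bound for $b$, and hence for $v$. The map $\Phi$ is the flow $\Phi_b$ of $b$, followed by a rotation about the axis through the angle $\int_0^t\Omega\circ\Phi_b$. Hence $\|\nabla\Phi\|_\infty\lessapprox1$, and $\|(\nabla\Phi)^{-1}\|_\infty\lessapprox1$ because $\det\nabla\Phi=1$. Now differentiate $\partial_t(\Phi-\id)=v\circ\Phi$. Each derivative solves a linear equation with propagator $\nabla\Phi(t)\nabla\Phi(t')^{-1}$ and a source involving only lower derivatives of $\Phi$. Induction gives (1).

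(2) As $x^\perp\cdot\nabla\Omega=0$, we have $|\Sym\nabla(\Omega x^\perp)|=\frac12r|\nabla\Omega|$. On the column $\Omega=\nu Nf/|y_h|^2$, so \eqref{colest} gives
\begin{align}\label{Om}
\Omega=\nu N\phi_1\phi_2+O(1),\qquad r\partial_r\Omega=\nu N|y_h|\phi_1'\phi_2+O(1),\qquad r\partial_z\Omega=O(1).
\end{align}
By \eqref{profile}, $\|\Sym\nabla v\|_\infty\le\nu N+O(n)$.

(3) In the variable $y$, the trajectory of $x_0$ stays within $o(1)$ of the circle $|y_h|=y_3=1$. In particular $|\Phi(t,x_0)|\le\ell e^{C\Sigma}\to0$. The vector $\mathbf k$ is the gradient of the axisymmetric scalar which is transported by $v$ and equals $z$ initially. In the variable $y$ this scalar is transported by $w+h$, so its $y$-gradient is $\ell(e_3+O(\nu^2+e^{-n/2}))$. Returning to $x$ multiplies the ratio of horizontal to vertical components by $N^{3/2}$. By \eqref{nuN}, $\mathbf k/|\mathbf k|=e_3+o(1)$ along the trajectory.

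Since $e_3\cdot(a\cdot\nabla)(\Omega x^\perp)=0$, the last term of \eqref{amp} has size $(o(\nu N)+O(n))|a|$. The frame $(e_r,e_\theta,e_3)$ turns at rate $\Omega$. Up to errors of the same size, \eqref{profile} and \eqref{Om} give
\begin{align*}
\dot a^r=2\Omega a^\theta=\nu Na^\theta,\qquad\dot a^\theta=-(2\Omega+r\partial_r\Omega)a^r=\nu Na^r,\qquad\dot a^z=0.
\end{align*}
Let $t_1$ be the first time at which $\nu N=n^2$. For $t\ge t_1$ we have $\nu N\gtrsim n^2$ by \eqref{Dbd}, so all errors are $o(\nu N)|a|$. Let $a^+=(a^r+a^\theta)/\sqrt2$, and let $a^-$ be the part of $a$ orthogonal to $e_r+e_\theta$. On the cone $|a^-|\le a^+$,
\begin{align*}
\dot a^+\ge(1-o(1))\nu Na^+,\qquad\frac d{dt}|a^-|\le o(\nu N)a^+.
\end{align*}
So the cone is invariant. Choose $a(t_1)\ne0$ in the cone and orthogonal to $\mathbf k(t_1)$. On $[0,t_1]$ both $|a|$ and $G$ change by a factor $e^{O(n^2)}$. After normalizing $|a(0)|=1$, we obtain $|a(t)|\gtrapprox G(t)$ and $a(0)\cdot e_3=0$. It remains to put
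\begin{align*}
a_0(x)=\chi_0(x)\bigl(\ell^{-1}a^r(0)\,x_h+\ell^{-2}a^\theta(0)\,zx^\perp\bigr).
\end{align*}
\end{proof}

\section{Norm inflation by waves of large amplitude}\label{s5}
Let $v$ be the solution just constructed, and set
\begin{align*}
\lambda=e^{\tau/10},\quad\kappa=\lambda^{-s/12},\quad\mu=\kappa^{-1/4},\quad\rho_0=\kappa^{1/2},\quad\gamma(t)=\kappa^4e^{-\tau}G(t).
\end{align*}
The function $\gamma$ will be the size of the wave. By \eqref{G},
\begin{align}\label{gam}
\gamma(0)\le\lambda^{-10},\qquad\gamma\le\kappa^4\ \text{ on }[0,1],\qquad\gamma\ge\lambda^{-2s/3}\ \text{ on }[\epsilon,1].
\end{align}
Any fixed positive power of $\kappa$ absorbs the loss hidden in $\lessapprox$.

\subsection{The analytic setting}
From now on $y\in\R^3$ is a Lagrangian label, $\vartheta\in\mathbb T=\R/2\pi\mathbb Z$, and $\partial=(\nabla_y,\partial_\vartheta)$. Let $\mathcal A_\rho$ consist of the real functions on $\R^3\times\mathbb T$ that extend holomorphically to $|\operatorname{Im}(y,\vartheta)|<\rho$ with
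\begin{align*}
\|f\|_\rho=\sup_{h\in\R^4,\,|h|<\rho}\|f(\cdot+ih)\|_{H^4(\R^3\times\mathbb T)}<\infty.
\end{align*}
This is an algebra. Cauchy's estimate, Moser's product estimate and the embedding $H^3\subset L^\infty$ give
\begin{align}\label{tame}
\|\partial f\|_{\rho'}\lesssim\frac{\|f\|_\rho}{\rho-\rho'},\qquad\|\partial f_1\,\partial f_2\|_\rho\lesssim\|\partial f_1\|_\rho\|f_2\|_\rho+\|f_1\|_\rho\|\partial f_2\|_\rho.
\end{align}
We also use the three lines theorem in the following form: a function which is negligible in $H^4$ and $O(\lambda^C)$ in $\mathcal A_{4\rho_0}$ is negligible in $\mathcal A_{2\rho_0}$, together with each of its derivatives.

We replace $v$ and $\Phi$ by
\begin{align*}
V=P_{\le\mu}v,\qquad Y=\id+P_{\le\mu}(\Phi-\id),
\end{align*}
and put $F_0=\nabla Y$, $A_0=(\nabla V)\circ Y$. By Proposition \ref{propback}(1), $V-v$ and $Y-\Phi$ are negligible in every $H^m$. Each derivative of $V$, $Y-\id$ and $\partial_tY$ is $\lessapprox1$ in $\mathcal A_{4\rho_0}$.

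Suppose that $\rho\le4\rho_0$ and $\|Z\|_\rho\le\kappa^2$. Then $X=Y+Z$ maps the strip of width $\rho$ into the strip of width $1/\mu$. If $\hat\varphi$ is supported in $B(0,4\mu)$, the derivatives of $\varphi$ of order at most five are $\lesssim\|\varphi\|_{H^8}$ on the latter strip. The formula $\varphi(X)=\varphi(y)+\int_0^1(X-y)\cdot\nabla\varphi(y+\theta(X-y))\,d\theta$ and the chain rule then yield
\begin{align}\label{comp}
\|\varphi\circ(Y+Z)\|_\rho\lessapprox\|\varphi\|_{H^8}.
\end{align}
Applied to $\nabla\varphi$ and $\nabla^2\varphi$, this also controls differences and Taylor remainders in $Z$.

The truncation creates two errors,
\begin{align*}
\mathcal R=V\cdot\nabla V-P_{\le\mu}(v\cdot\nabla v),\qquad\mathsf e=V\circ Y-\partial_tY.
\end{align*}
The field $V$ solves the Euler equation with force $\mathcal R$, and $\mathcal R$ is negligible in every $H^m$. By \eqref{comp} and the three lines theorem, $\mathsf e$ and $\nabla\mathsf e$ are negligible in $\mathcal A_{2\rho_0}$.

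Let $\nabla_\lambda=\nabla_y+\lambda e_3\partial_\vartheta$. Call $W$ \emph{solenoidal} if $\nabla_\lambda\cdot W=0$, and let $\mathbb P$ be the $L^2$ projection onto such fields. It is a Fourier multiplier of norm one. For a matrix $F=F(y)$ put
\begin{align*}
\Pi_F=(\mathbb PF^TF\mathbb P)^{-1}\mathbb PF^T,
\end{align*}
where the inverse is taken on solenoidal fields. For $F=\nabla\Phi$ we have $F^TF\gtrapprox1$, so $\Pi_F$ has norm $\lessapprox1$ on $L^2$. Since $\partial$ commutes with $\mathbb P$, Leibniz's rule gives the same bound on $H^m$, and also for the commutator $[\partial^m,\Pi_F]:H^{m-1}\to L^2$.

By a Neumann series, $F\mapsto\Pi_F$ extends holomorphically to complex $F$ with $\|F-\nabla\Phi\|_{H^4}\le\kappa^{1/4}$. It takes values in the bounded operators on $H^4$, with norm and Lipschitz constant $\lessapprox1$. As $\mathbb P$ commutes with translations, $(\Pi_FW)(\cdot+ih)=\Pi_{F(\cdot+ih)}W(\cdot+ih)$. Hence these bounds hold on $\mathcal A_\rho$, $\rho\le2\rho_0$, whenever $\|F-F_0\|_\rho\le\kappa$. None of them involves a power of $\lambda$.

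\subsection{The lifted system}
Write $W=\bar W+W'$, where $\bar W$ is the mean in $\vartheta$. The unknowns are a solenoidal field $W(t,y,\vartheta)$, a vector $Z(t,y)$ and a matrix $E(t,y)$. With
\begin{align*}
X=Y+Z,\qquad F=F_0+E,\qquad A=(\nabla V)\circ X,
\end{align*}
we consider
\begin{align}\label{lift}
\begin{cases}
\partial_tW=-\Pi_F\bigl[2AFW+(W\cdot\nabla)(F\bar W)+(W'\cdot\nabla_\lambda)(FW)+\mathcal R\circ X\bigr],\\
\partial_tZ=V\circ X-V\circ Y+F\bar W+\mathsf e,\\
\partial_tE=AF-A_0F_0+\nabla(F\bar W)+\nabla\mathsf e,\\
Z(0)=0,\quad E(0)=0.
\end{cases}
\end{align}
The fast derivative is multiplied only by $W'$. Since $W'$ is solenoidal,
\begin{align}\label{key}
W'\cdot\nabla_\lambda=W'\cdot\nabla_y-(\partial_\vartheta^{-1}\dv_yW')\,\partial_\vartheta ,
\end{align}
so $\lambda$ enters \eqref{lift} only through $\mathbb P$.

\begin{lem}\label{lemlift}
Let $(W,Z,E)$ solve \eqref{lift} on $[0,1]$ in some $\mathcal A_\rho$, with $\|Z\|_\rho\le\kappa^2$ and $\|E\|_\rho\le\kappa$. Then $X(t)$ is a volume-preserving diffeomorphism, $F=\nabla X$, and
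\begin{align}\label{ansatz}
\tilde u(t,X(t,y))=V(t,X(t,y))+F(t,y)W(t,y,\lambda y_3)
\end{align}
defines a smooth solution of \eqref{euler}.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemlift}]
We have $\partial_t(E-\nabla Z)=A(E-\nabla Z)$, so $F=\nabla X$. Consequently
\begin{align*}
\partial_tX=V\circ X+F\bar W,\qquad\partial_tF=AF+\nabla(F\bar W).
\end{align*}
The first identity says that the composition of $X$ with the flow of $-\bar W$ is the flow of $V$. Both fields are divergence-free, so $X$ is a volume-preserving diffeomorphism. The field $W(t,y,\lambda y_3)$ is divergence-free, and hence so is its push-forward $\tilde u-V$.

Let $p$ be the pressure of $v$. The velocity $\tilde u\circ X$ differs from $\partial_tX$ by $FW'$. So on the graph $\vartheta=\lambda y_3$ the chain rule gives
\begin{align*}
(\partial_t\tilde u+\tilde u\cdot\nabla\tilde u+\nabla P_{\le\mu}p)\circ X=\partial_t(FW)+(W'\cdot\nabla_\lambda)(FW)+AFW+\mathcal R\circ X.
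\end{align*}
Call the right side $H$. The first equation of \eqref{lift} says that $\mathbb PF^TH=0$, that is, $\nabla_\lambda\times(F^TH)=0$. The restriction of $F^TH$ to the graph is therefore a gradient in $y$. Equivalently, $\partial_t\tilde u+\tilde u\cdot\nabla\tilde u$ is a gradient in $x$.
\end{proof}

Put $U=(W,\kappa Z,\kappa^2E)$ and write \eqref{lift} as $\partial_tU=\mathcal L_0U+\mathcal N(U)$, where
\begin{align*}
\mathcal L_0U=\bigl(-2\Pi_{F_0}A_0F_0W,\ \kappa A_0Z,\ \kappa^2A_0E\bigr).
\end{align*}
Let $\mathcal L$ be the same operator with $(\nabla\Phi,\mathbf A)$ in place of $(F_0,A_0)$.

\begin{lem}\label{lemest}
Let $\rho\le2\rho_0$.
\begin{enumerate}
\item For $t'\le t$, the propagator $\mathcal S(t,t')$ of $\mathcal L_0$ has norm $\lessapprox\gamma(t)/\gamma(t')$ on $H^4$ and on $\mathcal A_\rho$. Moreover $\|\mathcal L_0-\mathcal L\|_{H^4\to H^4}\lessapprox\rho_0$.
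\item $\|\mathcal N(0)\|_\rho$ is negligible. If $\|U_1\|_\rho,\|U_2\|_\rho\le\kappa^3$, then
\begin{align*}
\|\mathcal N(U_1)-\mathcal N(U_2)\|_\rho\lessapprox{}&\kappa\|\partial(U_1-U_2)\|_\rho\\
&+\bigl(\kappa+\|\partial U_1\|_\rho+\|\partial U_2\|_\rho\bigr)\|U_1-U_2\|_\rho.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemest}]
(1) Suppose that $\partial_tU=\mathcal LU$, and let $F=\nabla\Phi$. For solenoidal $W$ and any $H$ we have $\langle FW,F\Pi_FH\rangle=\langle FW,H\rangle$. Since $\partial_tF=\mathbf AF$,
\begin{align*}
\tfrac12\frac d{dt}\|FW\|_2^2=-\langle FW,\mathbf AFW\rangle\le\|\Sym\nabla v\|_\infty\|FW\|_2^2.
\end{align*}
The same growth rate holds for $Z$ and $E$. By Proposition \ref{propback}(2), the propagator of $\mathcal L$ has norm $\lessapprox\gamma(t)/\gamma(t')$ on $L^2$. The commutator $[\partial^m,\mathcal L]$ maps $H^{m-1}$ to $L^2$ with norm $\lessapprox1$. Duhamel's formula and induction on $m$ then give the same bound on $H^4$.

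Now let $|h|<2\rho_0$. On the slice $\operatorname{Im}(y,\vartheta)=h$, the operator $\mathcal L_0$ acts with coefficients $F_0(\cdot+ih)$ and $A_0(\cdot+ih)$. These differ from $\nabla\Phi$ and $\mathbf A$ by $\lessapprox\rho_0$ in $H^4$. So on each slice $\mathcal L_0$ is a perturbation of $\mathcal L$ of size $\lessapprox\rho_0$. Apply Duhamel's formula and Gronwall's inequality to $\|U(t,\cdot+ih)\|_{H^4}/\gamma(t)$. Since $\rho_0$ is a fixed power of $\kappa$, the perturbation costs only a factor $1+o(1)$.

(2) We have $\mathcal N(0)=(-\Pi_{F_0}(\mathcal R\circ Y),\kappa\mathsf e,\kappa^2\nabla\mathsf e)$, which is negligible. On the given ball, $\|W\|_\rho\le\kappa^3$, $\|Z\|_\rho\le\kappa^2$ and $\|E\|_\rho\le\kappa$. The coefficients $A$, $F$, $\Pi_F$ are Lipschitz functions of $U$ with constant $\lessapprox\kappa^{-2}$, and for $A$ the constant is $\lessapprox\kappa^{-1}$. The nonconstant terms without derivatives of $U$ are
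\begin{gather*}
(\Pi_FAF-\Pi_{F_0}A_0F_0)W,\qquad\Pi_F(\mathcal R\circ X),\\
\kappa(V\circ X-V\circ Y-A_0Z),\qquad\kappa F\bar W,\qquad\kappa^2(A-A_0)F.
\end{gather*}
By \eqref{comp}, each of them has Lipschitz constant $\lessapprox\kappa$.

In the third equation there remains $\kappa^2(\nabla F_0)\bar W+\nabla(\kappa^2E)\bar W+\kappa^2F\nabla\bar W$, which satisfies the stated bound directly. By \eqref{key}, what remains in the first equation is $\Pi_F$ applied to terms of the types
\begin{align*}
(\nabla F_0)WW,\qquad(\nabla E)WW,\qquad FW\partial W,\qquad F(\partial\,\partial_\vartheta^{-1}W')(\partial W).
\end{align*}
We use the algebra property for the first three types and \eqref{tame} for the last. In each resulting difference, every factor $\kappa^{-2}$ coming from $E$ is accompanied by its own factor $\|W\|_\rho\le\kappa^3$. This proves the estimate.
\end{proof}

\begin{prop}[A wave of large amplitude]\label{propwave}
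For large $n$ there are a symmetric smooth solution $u$ on $[0,1]$ and volume-preserving diffeomorphisms $X(t)$ with the following properties.
\begin{enumerate}
\item $u(0)\in C_c^\infty(B(0,1))$ and $\|u(0)-v(0)\|_{W^{5,1}}\to0$.
\item $\|X(t)-\Phi(t)\|_{C^1}\lesssim\kappa$, and the amplitude $a$ of Proposition \ref{propback} satisfies $\|a(t)\|_{C^1}\lessapprox G(t)$.
\item Uniformly for $0\le t\le1$ and $y\in\R^3$,
\begin{align}\label{wave}
\bigl|(u-v)(t,X(t,y))-\gamma(0)a(t,y)\cos(\lambda y_3)\bigr|\lessapprox\kappa^{1/2}\gamma(t).
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{propwave}]
\texttt{Step 1}. Analytic data with very small tails. Fix $R_0<R_1<R_2<1$ and put
\begin{align*}
\chi_\mu(x)=\exp\bigl(-(x\cdot x/R_1^2)^{\lfloor\mu\rfloor}\bigr),\qquad\mathcal J\varphi=\chi_\mu P_{\le\mu}\varphi,\qquad\psi=a_0\times e_3.
\end{align*}
The function $\chi_\mu$ is bounded for $|\operatorname{Im}x|\le8\rho_0$. Indeed, the power in the exponent has modulus at most one if $|\operatorname{Re}x|\le R_1/2$, and it has argument $O(\mu\rho_0)=o(1)$ otherwise.

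Let $\varphi$ be $\Psi$ or $\psi$. For real $|x|\le(R_0+R_1)/2$, the function $\chi_\mu-1$ and its derivatives are $O(e^{-c\mu})$. Outside this ball $P_{\le\mu}\varphi$ is negligible, by the decay of the kernel. So $\mathcal J\varphi-P_{\le\mu}\varphi$ and $\mathcal J\varphi-\varphi$ are negligible in every $W^{m,1}$. By the three lines theorem, the first difference and its derivatives are also negligible in $\mathcal A_{2\rho_0}$. We prescribe the solenoidal datum
\begin{align*}
W(0)=\curl(\mathcal J\Psi-P_{\le\mu}\Psi)+\gamma(0)\lambda^{-1}\nabla_\lambda\times(\mathcal J\psi\,\sin\vartheta).
\end{align*}
It satisfies $\|W(0)\|_{2\rho_0}\lessapprox\gamma(0)$.

\texttt{Step 2}. The fixed point. We use a weighted norm of the kind introduced by Asano \cite{Asano}. Let $d=d(t,\rho)=\rho_0(1-t/2)-\rho$ and
\begin{align*}
\tn U=\sup_{0\le t\le1,\ \rho>0,\ d>0}\gamma(t)^{-1}\bigl(\|U(t)\|_\rho+(\rho_0d)^{1/2}\|\partial U(t)\|_\rho\bigr).
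\end{align*}
On the ball $\tn U\le\kappa^{-1}$ of functions continuous in time, consider
\begin{align*}
\mathcal TU(t)=\mathcal S(t,0)(W(0),0,0)+\int_0^t\mathcal S(t,t')\mathcal N(U(t'))\,dt'.
\end{align*}
By Lemma \ref{lemest} and Cauchy's estimate, $\tn{\mathcal T0}\lessapprox1$. By \eqref{gam}, elements of the ball satisfy $\|U\|_\rho\le\kappa^3$ and $\|\partial U\|_\rho\le\kappa^3(\rho_0d)^{-1/2}$. For two of them put $I=\mathcal S(t,t')(\mathcal N(U_1)-\mathcal N(U_2))(t')$ and $d'=d(t',\rho)$. Then
\begin{align*}
\|I\|_\rho+d'\|\partial I\|_\rho\lessapprox\kappa(\rho_0d')^{-1/2}\gamma(t)\tn{U_1-U_2}.
\end{align*}
The first term is bounded by Lemma \ref{lemest}. For the second, use that bound at radius $\rho+d'/2$ and apply Cauchy's estimate. Moreover
\begin{align*}
\int_0^t(d')^{-1/2}dt'\le4\rho_0^{-1/2},\qquad\int_0^t(d')^{-3/2}dt'\le4\rho_0^{-1}d^{-1/2}.
\end{align*}
Thus $\mathcal T$ has Lipschitz constant $\lessapprox\kappa/\rho_0=\kappa^{1/2}$ and maps the ball into itself. Its fixed point solves \eqref{lift} and satisfies
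\begin{align}\label{fix}
\tn U\lessapprox1,\qquad\tn{U-\mathcal S(\cdot,0)U(0)}\lessapprox\kappa^{1/2}.
\end{align}
Lemma \ref{lemlift} now gives a smooth solution $\tilde u$, and $\|X-\Phi\|_{C^1}\lesssim\kappa$. Cauchy's estimate and \eqref{ansatz} show that $\|\tilde u\|_{H^4}\le\lambda^C$.

\texttt{Step 3}. The leading term. Since $a\cdot\mathbf k=0$, equation \eqref{amp} can be written as
\begin{align*}
\partial_ta=-\mathbf Aa+2|\mathbf k|^{-2}(\mathbf k\mathbf k^T\mathbf A-\mathbf A^T\mathbf k\mathbf k^T)a.
\end{align*}
The second matrix is antisymmetric, so this equation has a propagator of size $\lessapprox G(t)/G(t')$. Differentiating in $y$ gives $\|a(t)\|_{H^m}\lessapprox G(t)$ for every $m$, which completes (2).

Let $\tilde a=(\nabla\Phi)^{-1}a$, so that $\tilde a\cdot e_3=0$. Define the solenoidal field
\begin{align*}
W^a=\lambda^{-1}\nabla_\lambda\times\bigl((\tilde a\times e_3)\sin\vartheta\bigr)=\tilde a\cos\vartheta+\lambda^{-1}\curl(\tilde a\times e_3)\sin\vartheta.
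\end{align*}
With $c=2\mathbf k\cdot\mathbf Aa/|\mathbf k|^2$, equation \eqref{amp} gives
\begin{align*}
(\nabla\Phi)^T(\nabla\Phi\,\partial_t\tilde a+2\mathbf A\nabla\Phi\,\tilde a)\cos\vartheta=c\,e_3\cos\vartheta=\lambda^{-1}\bigl(\nabla_\lambda(c\sin\vartheta)-\nabla c\,\sin\vartheta\bigr).
\end{align*}
As $\mathbb P\nabla_\lambda=0$, the triple $(W^a,0,0)$ solves $\partial_tU=\mathcal LU$ with an error $\lessapprox\lambda^{-1}G(t)$ in $H^4$. It therefore solves $\partial_tU=\mathcal L_0U$ with an error $\lessapprox\rho_0G(t)$. Also $W(0)-\gamma(0)W^a(0)$ is negligible. By Lemma \ref{lemest}(1) and \eqref{fix},
\begin{align*}
\|W(t)-\gamma(0)\tilde a(t)\cos\vartheta\|_{H^4}\lessapprox\kappa^{1/2}\gamma(t).
\end{align*}
Since $\|F-\nabla\Phi\|_\infty\lesssim\kappa$ and $V-v$ is negligible, \eqref{wave} holds for $\tilde u$.

\texttt{Step 4}. Compact support. We have $\tilde u(0)=\curl\tilde\Psi$, where
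\begin{align*}
\tilde\Psi=\mathcal J\Psi+\gamma(0)\lambda^{-1}(\mathcal Ja_0)\times(e_3\sin\lambda z)
\end{align*}
is symmetric. By \eqref{gam}, $\|\tilde u(0)-v(0)\|_{W^{5,1}}\lessapprox\lambda^{-5}$. Let $\chi_1\in C_c^\infty(B(0,1))$ be radial and equal to one on $B(0,R_2)$, and set $u(0)=\curl(\chi_1\tilde\Psi)$. Because of the factor $\chi_\mu$,
\begin{align*}
\|u(0)-\tilde u(0)\|_{H^3\cap W^{5,1}}\le\exp(-e^{c\mu})
\end{align*}
for some $c>0$. Since $\mu$ is a positive power of $\lambda$, this is negligible even after multiplication by $\exp(C\lambda^C)$. By Lemma \ref{std}(2), $u$ is smooth on $[0,1]$ and $u-\tilde u$ is negligible in $H^3\subset L^\infty$. It is symmetric by uniqueness.
\end{proof}

We can now state the building block for all three theorems. Here we no longer assume that the vorticity vanishes near the origin.

\begin{prop}[Inflation of low order norms]\label{propmain}
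Let $v^{(g)}$ be a symmetric smooth solution on $[0,1]$ with datum in $C_c^\infty(B(0,1))$. Let $q>1$ and $s,\epsilon\in(0,1)$. Then there is a symmetric smooth solution $u$ on $[0,1]$, with datum in $C_c^\infty(B(0,1))$, such that
\begin{align*}
\|u(0)-v^{(g)}(0)\|_{\mathcal X_q}<\epsilon,\qquad[u(t)]_{s,B(0,\epsilon)}>\frac1\epsilon\quad\text{for all }\epsilon\le t\le1.
\end{align*}
\end{prop}

\begin{proof}[Proof of Proposition \ref{propmain}]
We may assume $q<\infty$. By symmetry, $v^{(g)}(0,x)$ is the sum of a diagonal linear field and a divergence-free remainder $H(x)=O(|x|^2)$. We have $H=\curl\Theta$, where $\Theta(x)=-x\times\int_0^1\theta H(\theta x)\,d\theta$ is symmetric and $O(|x|^3)$. Subtracting $\curl(\chi_0(x/\varrho)\Theta)$ from the datum removes its vorticity near the origin. The change is $O(\varrho)$ in $\mathcal X_q$ and $O(\varrho^{1/2})$ in $H^3$. By Lemma \ref{std}(2) we may therefore assume that $v^{(g)}$ is as in Section \ref{s4}.

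Take $u$ from Proposition \ref{propwave}. By \eqref{small} and \eqref{data}, $\|u(0)-v^{(g)}(0)\|_{\mathcal X_q}\to0$. By Propositions \ref{propback}(3) and \ref{propwave}(2), there is a ball $O$ centered at $x_0$, of radius $\gtrapprox1$, such that for all $t$
\begin{align*}
X(t,O)\subset B(0,\epsilon),\qquad|a(t,y)-a(t,x_0)|\le\tfrac1{10}|a(t,x_0)|\quad\text{for }y\in O.
\end{align*}
Consider the pairs $y,y'\in O$ with $|y-y'|\le10/\lambda$, $\cos\lambda y_3\ge\frac12$ and $\cos\lambda y_3'\le-\frac12$. They form a set of measure $\gtrapprox\lambda^{-3}$. For such a pair, the increments of $X$ and of $v\circ X$ are $\lessapprox\lambda^{-1}$. For $t\ge\epsilon$ we have $\lambda^{-1}\le\lambda^{-1/3}\gamma(t)$ by \eqref{gam}. So \eqref{wave} shows that the increment of $u\circ X$ is $\gtrapprox\gamma(t)$. Since $X$ preserves volume,
\begin{align*}
[u(t)]_{s,B(0,\epsilon)}\gtrapprox\lambda^{-3}\cdot\lambda^{3+s}\gamma(t)\ge\lambda^{s/3}.
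\end{align*}
It remains to take $n$ large.
\end{proof}

\section{From one patch to infinitely many}\label{s6}
The scaling $u\mapsto Tu(Tt,x)$ allows us to take $T=1$. To treat a background without symmetry, we place the new patch far away.

\begin{lem}\label{lemfar}
Let $v$ be any smooth solution on $[0,1]$, and let $q>1$, $s,\epsilon\in(0,1)$ and $m\ge1$. There are a smooth solution $u$ on $[0,1]$ and a ball $O$ of radius $\epsilon$ such that $u(0)-v(0)\in C_c^\infty$ and
\begin{align*}
\|u(0)-v(0)\|_{\mathcal X_q}<\epsilon,\quad\sup_t\|u-v\|_{C^m(B(0,m))}<\epsilon,\quad[u(t)]_{s,O}>\frac1\epsilon\ \text{ on }[\epsilon,1].
\end{align*}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemfar}]
Apply Proposition \ref{propmain} with zero background and parameter $\epsilon/2$, and call the result $u'$. The field $v+u'(\cdot-x_*)$ is bounded in every Sobolev space, uniformly in $x_*$. It solves the Euler equation with a force which tends to zero in every Sobolev space as $|x_*|\to\infty$. By Lemma \ref{std}(2), the solution $u$ with the same datum is smooth on $[0,1]$ for large $|x_*|$, and it differs from this field by $o(1)$ in $H^{m+2}$. Also $u'(\cdot-x_*)\to0$ in $C^m(B(0,m))$ and $v\to0$ in $C^1(B(x_*,1))$, uniformly in time. Take $O=B(x_*,\epsilon)$ with $|x_*|$ large.
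\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Put $u^1=u^{(g)}$ and $q_j=\min(q,1+1/j)$. For $j\ge2$ we construct smooth solutions $u^j$ on $[0,1]$ and balls $O_j$ of radius $1/j$ such that $u^j(0)-u^{j-1}(0)\in C_c^\infty$ and
\begin{align*}
\|u^j(0)-u^{j-1}(0)\|_{\mathcal X_{q_j}}<\epsilon_j,\qquad[u^j(t)]_{1/j,O_j}>j\quad\text{for }1/j\le t\le1.
\end{align*}
The number $\epsilon_j\le2^{-j}\epsilon$ may be chosen after $u^1,\dots,u^{j-1}$. For Theorem \ref{thm2} we apply Proposition \ref{propmain} to $u^{j-1}$, and $O_j=B(0,1/j)$. For Theorem \ref{thm1} we apply Lemma \ref{lemfar}, and we also require
\begin{align}\label{loc}
\sup_t\|u^j-u^{j-1}\|_{C^j(B(0,j))}\le2^{-j}.
\end{align}

By Fatou's lemma, $[\,\cdot\,]_{s,O}$ is lower semicontinuous on $L^2$. The set $\{u^j(t):1/j\le t\le1\}$ is compact in $L^2$. So there is $0<\delta_j<1/j$ such that
\begin{align}\label{open}
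[f]_{1/j,O_j}>j\quad\text{whenever }\|f-u^j(t)\|_2\le\delta_j\text{ for some }t\in[1/j,1].
\end{align}
We choose the later $\epsilon_i$ so small that for every $j\ge2$
\begin{align}\label{tail}
\sum_{i>j}\|u^i(0)-u^{i-1}(0)\|_2\le\delta_j\exp\Bigl(-\int_0^1\|\nabla u^j\|_\infty\Bigr).
\end{align}

The differences $u^j(0)-u^{(g)}(0)$ converge in every $\mathcal X_{q'}$, $q'>1$. Their limit $u_0^{(p)}$ satisfies statement (1) of Theorem \ref{thm1} and has continuous vorticity. In the compact case it is supported in $\overline{B(0,1)}$.

By \eqref{ws} and \eqref{tail}, $\sup_t\|u^i-u^j\|_2\le\delta_j$ for $i>j$. Hence $u^j$ converges in $C([0,1];L^2)$ to an energy conserving weak solution $u$ with datum $u_0$. By the same two inequalities, every admissible solution with datum $u_0$ stays within $\delta_j$ of $u^j$ for all $j$. It therefore equals $u$.

Now fix $t>0$ and $0<s<1$. For all large $j$, \eqref{open} gives
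\begin{align*}
[u(t)]_{s,O_j}\ge[u(t)]_{1/j,O_j}>j.
\end{align*}
Together with \eqref{weaknorm}, this proves the loss of regularity in both theorems.

Finally, in the non-compact case \eqref{loc} gives $u^j\to u$ in $C([0,1];C^m_{loc})$ for every $m$. Since also $u^j\otimes u^j\to u\otimes u$ in $C([0,1];L^1)$, the pressures $(-\Delta)^{-1}\dv\dv(u^j\otimes u^j)$ converge in the same local spaces. The equation then yields statement (3) of Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $j\ge3$, consider the data in $\mathcal Y$ for which every admissible solution on $[0,1/j]$ satisfies
\begin{align*}
\int_0^{1/j}\|u(t)\|_{H^{2/j}}\,dt>j.
\end{align*}
Let $\mathcal U_j$ be the interior of this set. We claim that $\mathcal U_j$ is dense.

A divergence-free $C_c^\infty$ datum has a smooth solution on some $[0,T]$ with $T\le1/j$. By Lemma \ref{lemfar} and scaling, it can be approximated in $\mathcal Y$ by $C_c^\infty$ data whose solutions $u'$ are smooth on $[0,T]$ and have $[u'(t)]_{1/j,O}$ as large as we wish on $[T/2,T]$. Here $O$ is some ball of radius at most one. As in \eqref{open}, lower semicontinuity and \eqref{ws} transfer this bound to all admissible solutions whose data are close to $u'(0)$ in $L^2$. By \eqref{weaknorm}, $u'(0)\in\mathcal U_j$, which proves the claim.

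By Baire's theorem $\bigcap_j\mathcal U_j$ is a dense $G_\delta$ set. If $u_0$ lies in it and $u$ is admissible on $[0,T]$, then $\int_0^T\|u\|_{H^s}\,dt>j$ for every $j\ge\max(3,1/T,2/s)$.
\end{proof}

\end{document}
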